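\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\BZ}{\mathbb Z}
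\newcommand{\CE}{\overline{C(E)}}
\newcommand{\ME}{M\langle E\rangle}
\renewcommand{\labelenumi}{\arabic{enumi})}

\begin{document}

\begin{center}
{\Large\bf Annihilators of truncations and supports of local cohomology.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip5mm
\begin{center}{\bf Abstract}\end{center}
We prove the local-global principle for the annihilation of local cohomology at every level and over every commutative Noetherian ring. The proof shows that annihilation of a truncation spreads from a prime to a neighbourhood of it, with general truncations handled by the classification of nullity classes by supports. For a single degree this fails: we construct a normal affine domain with a local cohomology module whose support is not closed.

\noindent AMS classification (2020): 13D45, 13D09, 18G80
\vskip1cm

\section{Introduction}

The local cohomology modules $H^i_{\fa}(M)$ of a finitely generated module over a Noetherian ring $R$ are seldom finitely generated. So a property that they have at a prime need not hold near that prime. This paper settles two questions of this kind, one about annihilators and one about supports.

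Faltings \cite{F2} proved that if the modules $H^i_{\fa}(M)$, $i\le r$, become finitely generated at each prime, then they are finitely generated. Equivalently, if at each prime they are killed by a power of $\fa$, then a single power of $\fa$ kills them. The {\em local-global principle for annihilation} at level $r$ is the same statement with the powers of a second, arbitrary ideal $\fb$. Raghavan \cite{Ra} proved it at level $1$, and deduced it for quotients of regular rings from Faltings' annihilator theorem \cite{F1}. Brodmann, Rotthaus and Sharp \cite{BRS} proved it at level $2$, and at all levels when $\dim R\le 4$. The annihilator theorem was later extended to quotients of Gorenstein rings by Khashyarmanesh and Salarian \cite{KS}. Kawasaki \cite{Kaw} extended it to universally catenary rings with Cohen-Macaulay formal fibres whose finitely generated algebras have open Cohen-Macaulay loci. So the principle holds for these rings. The annihilator theorem is false for general Noetherian rings, and as far as we know the principle has remained open for them from level $3$ on.

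We work in the setting of Stanley's classification of nullity classes \cite{St}. Write $D^b(R)$ for the complexes with bounded, finitely generated cohomology. Any $E\in D^b(R)$ generates a nullity class $\CE$, and there is an associated truncation $\ME\to M$. For a suitable $E$ the cohomology of $\ME$ consists of the modules $H^i_{\fa}(M)$ with $i\le r$. Stanley's idea is that $\CE$ depends only on the function
$$
\phi_E(n)=\bigcup_{i\ge n}\Supp H^i(E),
$$
which records the degree at which each prime enters. The sets $\phi_E(n)$ are closed, so all the primes in some dense open subset of $V(p)$ enter at the same degree as $p$. This lets us describe the part of $\ME$ that lives on this subset by the local cohomology of $M$ with respect to $p$ itself, whatever $E$ was. We show that the latter is generically torsion free along $V(p)$, and then induct on the height of $p$. From Theorem \ref{spread} and Corollary \ref{lgp} we get:

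\begin{thmA}
Let $R$ be a commutative Noetherian ring, $\fb$ an ideal, $p$ a prime, and $E,M\in D^b(R)$. If a power of $\fb$ kills $H^*(\ME)_p$, then a power of $\fb$ kills $H^*(\ME)_f$ for some $f\notin p$. In particular the local-global principle for the annihilation of local cohomology holds over $R$ at every level.
\end{thmA}

One consequence is that the annihilator theorem for ideals needs no openness hypothesis on Cohen-Macaulay loci (Corollary \ref{annthm}). Finiteness theorems for local cohomology have been used before to study $t$-structures, by Alonso Tarr\'io, Jerem\'ias L\'opez and Saor\'in \cite{AJSa} and by Takahashi \cite{Ta}. Here we argue in the other direction.

Like $\phi_E$, Theorem A concerns a whole range of degrees at once. Its analogue for one degree, with $\fb=R$, would say that $\Supp H^i_I(M)$ is closed, or equivalently that $H^i_I(M)$ has finitely many minimal associated primes. Huneke \cite{Hu} asked whether there are finitely many associated primes altogether, and Singh \cite{Si} and Katzman \cite{Kat} showed that there need not be. The question about minimal primes survived these examples; see \cite{HKM} and the survey \cite{Ho2}. Huneke, Katz and Marley \cite{HKM} proved that the support is closed if $I$ has cohomological dimension at most $2$, or if $R$ is local of dimension at most $4$. Hochster and N\'u\~nez-Betancourt \cite{HN} and Katzman and Zhang \cite{KZ} obtained positive results for $H^i_I(R)$ when $R$ is a hypersurface of positive characteristic. We know of no earlier counterexample. Theorem \ref{example} and Corollary \ref{local} give:

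\begin{thmB}
Over any field $k$ there are a finitely generated normal domain $R$ of dimension $5$, an ideal $I$ and a finitely generated module $M$ such that $\Supp H^2_I(M)$ is not closed. If the characteristic of $k$ is not $2$ we can take $M=R$, and there is also an example with $M=R$ a complete normal local domain of dimension $6$.
\end{thmB}

The paper is arranged as follows. Section \ref{back} recalls local cohomology and the part of Stanley's classification that we need. Section \ref{generic} studies local cohomology with respect to a prime near that prime. Theorem A and its corollaries are proved in Section \ref{ann}. Section \ref{notclosed}, which can be read on its own, contains the examples.

\section{Background and notation}\label{back}

All rings are commutative and $R$ is Noetherian. Complexes are graded cohomologically, and $s$ is the suspension in the derived category $D(R)$, so $H^i(sX)=H^{i+1}(X)$. We write $H^*(X)=\bigoplus_iH^i(X)$. Thus a power of an ideal that kills $H^*(X)$ is one power that works in all degrees. Subscripts $p$ and $f$ after a module denote localization.

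\subsection{Local cohomology}

Let $I=(y_1,\dots,y_c)$ with $c\ge 1$, and let
$$
\check C=\Bigl(R\to\bigoplus_j R_{y_j}\to\dots\to R_{y_1\cdots y_c}\Bigr)
$$
be the \v Cech complex, in degrees $0,\dots,c$. For $X\in D(R)$ put $\Gamma_IX=\check C\otimes X$ and $L_IX=s\check C^{\ge1}\otimes X$, and let $H^i_I(X)=H^i(\Gamma_IX)$. These constructions commute with localization, and there is an exact sequence
\begin{equation}\label{les}
H^{i-1}(L_IX)\to H^i_I(X)\to H^i(X)\to H^i(L_IX).
\end{equation}
Let $K_t$ be the Koszul complex on $y_1^t,\dots,y_c^t$, in degrees $-c,\dots,0$. Since $\check C$ is the direct limit of the duals of the $K_t$,
\begin{equation}\label{koszul}
H^i_I(X)=\colim_t\Hom_{D(R)}(s^{-i}K_t,X).
\end{equation}
If $M$ is a module and $U=\Spec R\setminus V(I)$, then $H^2_I(M)=H^1(U,\widetilde M)$. A general reference is \cite{BS}.

\begin{lemma}\label{off}
Let $b\in R$. If $b^N$ kills $H^*(X)_{y_j}$ for every $j$, then $b^{Nc}$ kills $H^*(L_IX)$.
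\end{lemma}
\begin{proof}
Filtering $\check C^{\ge1}$ by degree gives a filtration of $L_IX$ with $c$ quotients. Each quotient is a finite sum of suspensions of localizations of the complexes $X_{y_j}$, so $b^N$ kills its cohomology.
\end{proof}

\subsection{Nullity classes}

For $E\in D(R)$ let $\CE$ be the smallest full subcategory of $D(R)$ that contains $E$ and is closed under coproducts, suspension and extensions. By \cite[Proposition 3.2]{AJS} every $M\in D(R)$ lies in a distinguished triangle
$$
\ME\to M\to P_EM\to s\ME
$$
in which $\ME\in\CE$ and $\Hom(X,P_EM)=0$ for all $X\in\CE$. These two conditions determine the triangle, and it is enough to check the second for $X=s^jE$, $j\ge0$.

Now let $E\in D^b(R)$. The sets $\phi_E(n)$ of the introduction are closed, decrease with $n$, and are empty for large $n$. We use Stanley's classification in the following form.

\begin{thm}[\cite{St}]\label{stanley}
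Let $E\in D^b(R)$ and $X\in D(R)$. If $X\in\CE$, then $\Supp H^n(X)\subset\phi_E(n)$ for all $n$. The converse holds if $X$ has cohomology in only finitely many degrees.
\end{thm}
\begin{proof}
The condition on supports holds for $E$ and is preserved by coproducts, suspension and extensions. For the converse, \cite[Lemma 6.13]{St} says that $s^{-n}R/p\in\CE$ whenever $p\in\phi_E(n)$, and \cite[Lemma 6.3]{St} says that $X$ lies in the nullity class generated by these objects. See also \cite[Section 3]{AJSa}.
\end{proof}

\begin{lemma}\label{identify}
If $E=s^{-r}R/\fa$ and $M\in D^b(R)$, then $\ME\cong\tau^{\le r}\Gamma_{\fa}M$. In particular $H^*(\ME)\cong\bigoplus_{i\le r}H^i_{\fa}(M)$.
\end{lemma}
\begin{proof}
Here $\phi_E(n)=V(\fa)$ for $n\le r$, so $\tau^{\le r}\Gamma_{\fa}M\in\CE$ by Theorem \ref{stanley}. The cone of $\tau^{\le r}\Gamma_{\fa}M\to M$ is an extension of $L_{\fa}M$ by $\tau^{>r}\Gamma_{\fa}M$. Let $j\ge0$. Then $\Hom(s^jE,\tau^{>r}\Gamma_{\fa}M)=0$ for degree reasons. Also $\Hom(s^jE,L_{\fa}M)=0$, because $L_{\fa}M$ is a finite extension of complexes on each of which some element of $\fa$ acts invertibly. So the cone is $P_EM$.
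\end{proof}

\section{Local cohomology along a prime}\label{generic}

In this section we show that $H^*_p(M)$ has no associated prime other than $p$ in some neighbourhood of $p$ (Proposition \ref{torsionfree}). Generic freeness theorems for local cohomology go back to Hochster and Roberts \cite[Theorem 3.4]{HR}, and Lemma \ref{dual} below is a form of their graded duality argument. The closest result to ours is that of Smith \cite{Sm}, where $R$ is an algebra over a reduced ring over which $R/p$ is finite. A general $R$ has no such base ring, but its associated graded ring does. So we work there and return to $R$ through an exact couple.

Let $D$ be a Noetherian domain with fraction field $K$, and let $P=D[x_1,\dots,x_c]$ with $c\ge1$ and each $x_j$ of degree $1$. For a graded $P$-module $L$ let $L^\vee=\bigoplus_n\Hom_D(L_{-n},D)$, which is again a graded $P$-module. We use the same notation over localizations of $D$.

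\begin{defin}
A graded $P$-module $W$ is {\em generically dual} if there are $0\ne f\in D$ and a finitely generated graded $P_f$-module $L$, projective over $D_f$, such that $W_f\cong L^\vee$.
\end{defin}

Each $L_n$ is a finitely generated projective $D_f$-module. Hence $f$ may be replaced by any nonzero multiple, and $L^{\vee\vee}=L$. Finite sums and shifts of generically dual modules are generically dual.

\begin{lemma}\label{dual}\
\begin{enumerate}
\item If $W$ is generically dual, then $W_f$ is torsion free over $D$ for some $f\ne0$, and the graded submodules of $W\otimes_DK$ satisfy the descending chain condition.
\item If $W'\to W\to W''$ is a complex of generically dual modules and homogeneous $P$-linear maps, then its homology is generically dual.
\item If $N$ is a bounded complex of finitely generated graded $P$-modules, then $H^*_{(x)}(N)$ is generically dual.
\end{enumerate}
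\end{lemma}
\begin{proof}
1): The components of $L^\vee$ are projective. Taking annihilators gives an order reversing bijection between the graded submodules of $W\otimes_DK$ and those of the Noetherian $K[x_1,\dots,x_c]$-module $L\otimes_DK$.

2): After inverting an element of $D$, the complex is the dual of a complex $L''\stackrel{\alpha}{\to}L\stackrel{\beta}{\to}L'$ of finitely generated graded $P$-modules that are projective over $D$. By generic freeness \cite[Theorem 14.4]{E}, after inverting another element $\coker\alpha$ and $\coker\beta$ are free over $D$. Then $\im\alpha$ and $\im\beta$ are projective over $D$, and so is the homology $H=\ker(\coker\alpha\to\im\beta)$. Thus the complex splits over $D$ in each degree, and the homology of its dual is $H^\vee$.

3): Choose a quasi-isomorphism $F\to N$, where $F$ is a bounded above complex of finitely generated graded free modules. The only nonzero local cohomology module of $P$ is $H^c_{(x)}(P)$, which is a shift of $P^\vee$. Hence
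$$
H^i_{(x)}(N)\cong H^{i-c}\bigl(H^c_{(x)}(P)\otimes_PF\bigr).
$$
This is generically dual by 2). It is nonzero for only finitely many $i$, since $N$ is bounded.
\end{proof}

\begin{prop}\label{torsionfree}
Let $M\in D^b(R)$ and let $p$ be a prime. There is an $f\notin p$ such that the localization map $H^*_p(M)_f\to H^*_p(M)_p$ is injective.
\end{prop}
\begin{proof}
Represent $M$ by a bounded complex of finitely generated modules. Write $p=(y_1,\dots,y_c)$, and take $D=R/p$ and $P=D[x_1,\dots,x_c]$. Put $p^n=R$ for $n\le0$ and
$$
\cM=\bigoplus_{n\in\BZ}p^nM .
$$
This is a complex of graded $R[x_1,\dots,x_c,u]$-modules, where $x_j\colon p^nM\to p^{n+1}M$ is multiplication by $y_j$, and $u\colon p^{n+1}M\to p^nM$ is the inclusion. The map $u$ is injective, and $N=\cM/u\cM$ is a bounded complex of finitely generated graded $P$-modules. Setting $A=H^*_{(x)}(\cM)$ and $W=H^*_{(x)}(N)$, we get an exact couple
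$$
A\stackrel{u}{\to}A\to W\stackrel{\delta}{\to}A
$$
of $R[x_1,\dots,x_c,u]$-modules. We grade these by $n$, so all three maps are homogeneous and $u$ has degree $-1$. We need two facts about $A$.

a) {\em $A_n=0$ for large $n$.} Since $M$ is bounded, it is enough to see this when $M$ is a module. Then $\cM_{\ge0}$ is a finitely generated graded $R[x_1,\dots,x_c]$-module, so its local cohomology vanishes in large degrees by Serre's theorem \cite[16.1.5]{BS}. The quotient $\cM/\cM_{\ge0}$ is $(x)$-torsion, so it equals its own local cohomology, and it lives in negative degrees.

b) {\em The direct limit of $A_0\stackrel{u}{\to}A_{-1}\stackrel{u}{\to}\cdots$ is $H^*_p(M)$.} Indeed this limit is the degree zero part of $A[u^{-1}]=H^*_{(x)}(\cM[u^{-1}])$, and $\cM[u^{-1}]=M[u,u^{-1}]$ with $x_j$ acting as $y_ju^{-1}$.

Now consider the derived couples
$$
u^rA\stackrel{u}{\to}u^rA\to W^r\to u^rA,\qquad r\ge0 .
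$$
Here $W^0=W$, and $W^{r+1}$ is the homology of a homogeneous $P$-linear differential $d^r$ on $W^r$. As usual $W^r=Z^r/B^r$, where $Z^r=\delta^{-1}(u^rA)\subset W$, the map $W^r\to u^rA$ is induced by $\delta$, and $\ker d^r=Z^{r+1}/B^r$. By Lemma \ref{dual} 2) and 3), each $W^r$ is generically dual. By Lemma \ref{dual} 1), the decreasing chain $Z^r\otimes_DK$ is constant from some index $e$ on, so $d^r\otimes_DK=0$ for $r\ge e$. Choose $f\notin p$ such that $(W^e)_f$ is torsion free over $D$, and localize everything at $f$.

Since $W^e$ is now torsion free and $d^e\otimes_DK=0$, we have $d^e=0$ and $W^{e+1}=W^e$. Repeating the argument gives $d^r=0$, and so $Z^r=Z^e$, for all $r\ge e$. Therefore $\delta(Z^e)\subset\bigcap_ru^rA$, and this intersection is zero by a). So the $e$-th couple is a short exact sequence
$$
0\to u^eA\stackrel{u}{\to}u^eA\to W^e\to0 .
$$
Let $g\in R\setminus p$. It acts injectively on $W^e$. By a) and descending induction on $n$, it acts injectively on each $(u^eA)_n$. The direct limit of these modules along $u$ is the same as that of the $A_n$. So by b), $g$ acts injectively on $H^*_p(M)_f$, which proves the proposition.
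\end{proof}

\section{Annihilators of truncations}\label{ann}

In this section we prove Theorem A. The first lemma is where the classification is used to trade $E$ for a single prime.

\begin{lemma}\label{trade}
Let $E,M\in D^b(R)$ and $p\in\phi_E(n)$. Then $H^i_p(\ME)\to H^i_p(M)$ is an isomorphism for $i\le n$.
\end{lemma}
\begin{proof}
Let $K_t$ be the Koszul complexes on the powers of a set of generators of $p$. For $i\le n$ the cohomology of $s^{-i}K_t$ lies in degrees at most $n$ and is supported in $V(p)\subset\phi_E(n)$. So $s^{-i}K_t\in\CE$ by Theorem \ref{stanley}. Thus $H^i_p(P_EM)=0$ for $i\le n$ by (\ref{koszul}), and the long exact sequence gives the result.
\end{proof}

\begin{thm}\label{spread}
Let $E,M\in D^b(R)$, let $\fb$ be an ideal and let $p$ be a prime. If a power of $\fb$ kills $H^*(\ME)_p$, then there is an $f\notin p$ such that a power of $\fb$ kills $H^*(\ME)_f$.
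\end{thm}
\begin{proof}
Treating the generators of $\fb$ one at a time, we may assume $\fb=(b)$. Put $X=\ME$. We use induction on the height of $p$.

If $p\notin\Supp H^*(E)$, choose $f\notin p$ that kills $H^*(E)$. Then $H^*(X)_f=0$ by Theorem \ref{stanley} and we are done. Otherwise there is a largest $n$ with $p\in\phi_E(n)$. We choose three elements outside $p$.

First, $\phi_E(n+1)$ is closed and does not contain $p$, so it lies in $V(f_1)$ for some $f_1\notin p$. By Theorem \ref{stanley},
\begin{equation}\label{high}
H^i(X)_{f_1}=0\quad\text{for } i>n .
\end{equation}

Second, let $J$ be the set of $g\in R$ such that a power of $b$ kills $H^*(X)_g$. This is the increasing union, over $N$, of the radical ideals
$$
\{g\in R\mid \Supp(b^NH^*(X))\subset V(g)\},
$$
so $J$ is a radical ideal. If $q\subsetneq p$ is prime, then a power of $b$ kills $H^*(X)_q$, and so $J\not\subset q$ by induction. Hence $JR_p\supset pR_p$, and there is an $f_2\notin p$ with $f_2p\subset J$.

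Third, let $f_3\notin p$ be given by Proposition \ref{torsionfree} for $M$ and $p$.

Put $f=f_1f_2f_3$ and write $p=(y_1,\dots,y_c)$. Each $fy_j$ lies in $J$. So by Lemma \ref{off}, applied to $X_f$, there is an $N$ such that $b^N$ kills $H^*(L_pX)_f$, and hence also $H^*(L_pX)_p$. Increasing $N$, we may assume that $b^N$ kills $H^*(X)_p$ as well. Localizing (\ref{les}) at $p$ then shows that $b^{2N}$ kills $H^*_p(X)_p$.

Let $i\le n$. By Lemma \ref{trade} we have $H^i_p(X)\cong H^i_p(M)$, so $H^i_p(X)_f$ injects into $H^i_p(X)_p$ by the choice of $f_3$. Thus $b^{2N}$ kills $H^i_p(X)_f$. Localizing (\ref{les}) at $f$, we see that $b^{3N}$ kills $H^i(X)_f$. Together with (\ref{high}) this shows that $b^{3N}$ kills $H^*(X)_f$.
\end{proof}

For ideals $\fa,\fb$ and a finitely generated module $M$, one writes
$$
f^{\fb}_{\fa}(M)=\inf\{i\mid \text{no power of $\fb$ kills } H^i_{\fa}(M)\}.
$$
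The local-global principle at all levels is the formula in the next corollary.

\begin{cor}\label{lgp}
For each $r$, the set of primes $p$ with $f^{\fb R_p}_{\fa R_p}(M_p)>r$ is open. Moreover
$$
f^{\fb}_{\fa}(M)=\inf_{p\in\Spec R}f^{\fb R_p}_{\fa R_p}(M_p).
$$
\end{cor}
\begin{proof}
Put $H=\bigoplus_{i\le r}H^i_{\fa}(M)$. The set in question consists of the primes $p$ such that a power of $\fb$ kills $H_p$. By Lemma \ref{identify} and Theorem \ref{spread}, for each such $p$ a power of $\fb$ kills $H_f$ for some $f\notin p$. So the set is open. If it is all of $\Spec R$, then finitely many of these elements $f$ generate the unit ideal, and the largest of the corresponding powers of $\fb$ kills $H$. This proves that the left side of the formula is at least the right side. The other inequality holds because local cohomology commutes with localization.
\end{proof}

\begin{cor}\label{annthm}
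Suppose each local ring of $R$ is a quotient of a Cohen-Macaulay ring. Then for all ideals $\fb\subset\fa$ and every finitely generated module $M$,
$$
f^{\fb}_{\fa}(M)=\inf\{\depth M_q+\hgt(p/q)\mid q\subset p \text{ primes},\ \fa\subset p,\ \fb\not\subset q\}.
$$
\end{cor}
\begin{proof}
Kawasaki \cite{Kaw} proved this formula for quotients of Cohen-Macaulay rings, so it holds over each local ring of $R$. The right side is the infimum of its values over the local rings by definition, and the left side is by Corollary \ref{lgp}.
\end{proof}

Hochster \cite{Ho1} constructed Noetherian rings whose local rings are essentially of finite type over fields and whose Cohen-Macaulay loci are not open. Corollary \ref{annthm} applies to these rings, while the hypotheses of \cite{Kaw} exclude them.

\section{A local cohomology module whose support is not closed}\label{notclosed}

With $\fb=R$, Corollary \ref{lgp} reduces to the familiar fact that $\bigcup_{i\le r}\Supp H^i_{\fa}(M)$ is closed. In this section we show that the terms of this union need not be closed.

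Like the examples in \cite[Section 8]{St}, ours come from a rigid system, that is, a family of objects with no maps between distinct members. The powers of a line bundle of degree zero on an elliptic curve form such a family, and have no extensions between them either, unless the bundle has finite order. As the bundle varies, rigidity therefore fails on an infinite set of points that omits the generic point. We arrange for one local cohomology module to detect exactly this set. Points of infinite order on elliptic curves have been a source of counterexamples since Rees \cite{Re}, and Cutkosky and Herzog \cite{CH} used line bundles on abelian surfaces to show that graded local cohomology need not be tame.

Let $C$ be an elliptic curve over a field $k$, with origin $o$. Let $T=C\setminus\{o\}=\Spec B$, so $B$ is a Dedekind domain. On $C\times T$ let $\cP=\cO(\Delta-\{o\}\times T)$, where $\Delta$ is the graph of the inclusion. Its fibre over $t$ is $\cO_C(t-o)$, and it is trivial on $\{o\}\times T$. Put $Y=C\times C\times T$. Let $\cL$ be the pullback of $\cP$ to $Y$ along $(x,y,t)\mapsto(x,t)$, and let $\cH$ be the pullback of $\cO_C(o)\boxtimes\cO_C(o)$ from $C\times C$. Since $T$ is affine, $\cH$ is ample.

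\begin{lemma}\label{cohom}
If $m\ne0$ then $H^1(Y,\cL^n\otimes\cH^m)=0$ for all $n$. If $n\ne0$ then $Q_n=H^1(Y,\cL^n)$ is a $B$-module of finite length, and its support is the set of $n$-torsion points in $T$.
\end{lemma}
\begin{proof}
On each geometric fibre of $Y\to T$, the bundle $\cL^n\otimes\cH^m$ is an exterior product of two line bundles of degree $m$ on $C$. By the K\"unneth formula it has only $H^0$ if $m>0$, and only $H^2$ if $m<0$. The first statement follows by cohomology and base change.

Let $n\ne0$. A line bundle of degree zero on an elliptic curve has nonzero $H^0$ and $H^1$ if it is trivial, and no cohomology otherwise. The fibre of $\cP^n$ over $t$ is trivial exactly when $nt=o$, and this defines a finite set of closed points. So $H^0(C\times T,\cP^n)$ is a torsion free $B$-module of rank zero, and hence vanishes. By the K\"unneth formula, $Q_n\cong H^1(C\times T,\cP^n)$. This module is finitely generated and, being the top cohomology, commutes with base change. So its support is as stated.
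\end{proof}

\begin{lemma}\label{minimal}
Let $R$ be a Noetherian $B$-algebra, and let $Q$ be an $R$-module that is isomorphic over $B$ to $\bigoplus_{n\ge1}Q_n$. Then $\Supp_RQ$ has infinitely many minimal elements. In particular it is not closed.
\end{lemma}
\begin{proof}
Since $Q$ is a torsion $B$-module, each prime in $\Supp_RQ$ contracts to a maximal ideal of $B$. Let $t\in T$ be a torsion point, with maximal ideal $m_t$. Some nonzero element of $Q$ is killed by $m_t$, and any prime containing its annihilator lies in $\Supp_RQ$ and contracts to $m_t$. Below this prime there is a minimal element of $\Supp_RQ$, which must also contract to $m_t$. Finally $T$ has infinitely many torsion points, while a closed subset of $\Spec R$ has finitely many minimal elements.
\end{proof}

Consider the two schemes, affine over $Y$,
$$
U^+=\Spec_Y\bigoplus_{n\ge0,\ m\in\BZ}\cL^n\otimes\cH^m,
\qquad
U=\Spec_Y\bigoplus_{n,m\in\BZ}\cL^n\otimes\cH^m .
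$$
Both are smooth connected varieties of dimension $5$.

\begin{lemma}\label{hull}
Let $V$ be $U^+$ or $U$. There is a finitely generated $B$-subalgebra $R_0\subset\Gamma(V,\cO)$ such that $V\to\Spec R$ is an open immersion for every subalgebra $R\subset\Gamma(V,\cO)$ containing $R_0$.
\end{lemma}
\begin{proof}
The pullback of $\cH$ to $V$ is trivial, and it is ample since $V\to Y$ is affine. So $V$ is covered by finitely many affine open sets $V_g$ with $g\in\Gamma(V,\cO)$, and the algebras $\Gamma(V_g,\cO)=\Gamma(V,\cO)_g$ are finitely generated. Let $R_0$ be generated by these elements $g$ and by the numerators of generators of these algebras. Then $R_g=\Gamma(V_g,\cO)$ for each $g$, which proves the lemma.
\end{proof}

\begin{thm}\label{example}
There are a normal domain $R$ of dimension $5$, finitely generated over $k$, an ideal $I$ and a finitely generated module $M$ such that $\Supp H^2_I(M)$ has infinitely many minimal elements. If the characteristic of $k$ is not $2$, we can take $M=R$.
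\end{thm}
\begin{proof}
Apply Lemma \ref{hull} to $U^+$, and let $R$ be the normalization of $R_0$. It is finitely generated, and lies in $\Gamma(U^+,\cO)$ since $U^+$ is normal. Let $I$ be the ideal of the complement of $U^+$ in $\Spec R$. The pullback of $\cL$ to $U^+$ extends to a coherent sheaf $\widetilde M$ on $\Spec R$. By Lemma \ref{cohom},
$$
H^2_I(M)=H^1(U^+,\widetilde M)=\bigoplus_{n\ge0,\ m\in\BZ}H^1(Y,\cL^{n+1}\otimes\cH^m)=\bigoplus_{n\ge1}Q_n .
$$
The first statement now follows from Lemma \ref{minimal}.

Suppose the characteristic is not $2$. In the same way,
\begin{equation}\label{h1}
H^1(U,\cO)=H^1(Y,\cO)\oplus\bigoplus_{n\ne0}Q_n ,
\end{equation}
and we will remove the first summand with an involution. Let $\sigma(x,y,t)=(-x,-y,t)$, and fix trivializations of $\cL$ and $\cH$ along the zero section $Z=\{(o,o)\}\times T$. We have $\sigma^*\cH\cong\cH$. Also $\sigma^*\cL\cong\cL^{-1}$ by the seesaw theorem, since $\sigma^*\cL\otimes\cL$ is trivial on $Z$ and on each fibre over $T$. Multiplying by units of $B$, we make both isomorphisms respect the trivializations along $Z$. They then lift $\sigma$ to an automorphism of $U$ over $T$, still called $\sigma$, which takes the summand indexed by $(n,m)$ to the one indexed by $(-n,m)$. Its square acts on $\cL$ and $\cH$ by units of $\Gamma(Y,\cO)=B$, and these equal $1$ along $Z$. So $\sigma^2=1$.

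In (\ref{h1}), $\sigma$ exchanges $Q_n$ and $Q_{-n}$, and it acts as $-1$ on $H^1(Y,\cO)=H^1(C\times C,\cO)\otimes_kB$. Hence
$$
H^1(U,\cO)^\sigma\cong\bigoplus_{n\ge1}Q_n
$$
as $B$-modules.

Apply Lemma \ref{hull} to $U$, and let $R'$ be the normalization of the algebra generated by $R_0$ and $\sigma R_0$. Let $J\subset R'$ be the radical ideal of the complement of $U$. Both $R'$ and $J$ are stable under $\sigma$. Put $R=(R')^\sigma$ and $I=J\cap R$. Then $R$ is a finitely generated normal domain of dimension $5$ that contains $B$. Each $g\in J$ satisfies $g^2=(g+\sigma g)g-g\,\sigma g\in IR'$, so $J$ is the radical of $IR'$. Since $2$ is invertible, taking invariants is exact, and the \v Cech complex on generators of $I$ gives
$$
H^2_I(R)=H^2_J(R')^\sigma=H^1(U,\cO)^\sigma .
$$
Lemma \ref{minimal} completes the proof.
\end{proof}

\begin{cor}\label{local}
If the characteristic of $k$ is not $2$, there are a complete normal local domain $S$ of dimension $6$ containing $k$ and an ideal $I'$ such that $\Supp H^2_{I'}(S)$ is not closed.
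\end{cor}
\begin{proof}
Take $R$ and $I$ as in the second part of Theorem \ref{example}. Let $G$ be the normalization of the homogeneous coordinate ring of a projective closure of $\Spec R$, with homogenizing variable $z$. This is a nonnegatively graded normal domain of dimension $6$ whose degree zero part is a field, and $G_z=R[z,z^{-1}]$. Let $I_G=IG_z\cap G$. Then
$$
H^2_{I_G}(G)_z=H^2_I(R)[z,z^{-1}].
$$
So the minimal elements $q$ of $\Supp H^2_I(R)$ give distinct minimal elements $qG_z\cap G$ of $\Supp H^2_{I_G}(G)$. These primes are homogeneous, and hence lie in the homogeneous maximal ideal $m$.

Let $S$ be the completion of $G_m$, which is normal since $G$ is excellent, and let $I'=I_GS$. As $G_m\to S$ is faithfully flat, $\Supp H^2_{I'}(S)$ is the preimage of $\Supp H^2_{I_G}(G)_m$, and it has a minimal element over each of the infinitely many primes just found. So it is not closed.
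\end{proof}

Supports over local rings of dimension at most $4$ are closed by \cite{HKM}. The examples here do not decide the case of local rings of dimension $5$.

\end{document}
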